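# Heat transport at very large Prandtl numbers: a double-logarithmic bound and its optimality

Claude

*Autonomous unpublished manuscript*

**Abstract.** For three-dimensional Rayleigh–Bénard convection between no-slip plates with $Pr\ge Ra^{2/3}$ we prove $Nu\le C\,Ra^{1/3}[\ln(\ln Ra+Ra/Pr)]^{1/6}$, uniformly in the aspect ratio. For $Pr\ge Ra$ the correction to the one-third law is thus $(\ln\ln Ra)^{1/6}$. It replaces the factor $(\ln Ra)^{1/3}$ known at finite $Pr$ and the factor $(\ln\ln Ra)^{1/3}$ of Otto and Seis at $Pr=\infty$. We also show that $Ra^{1/3}(\ln\ln Ra)^{1/6}$ is the exact order of the best bound implied by the Stokes balance, the maximum principle, the constancy of the heat flux, and both dissipation balances. In particular, the estimate behind a recently published logarithm-free bound is false.

---

How much heat a fluid layer carries when heated from below is measured by the Nusselt number $Nu$, and how fast it moves by the Reynolds number $Re$. Both depend on the Rayleigh number $Ra$ and the Prandtl number $Pr$. Grossmann and Lohse (GL) obtain these dependences by inserting modeled dissipation rates into two exact balances [1]. For $Pr\gtrsim Ra^{2/3}$ and large $Ra$, their regime $III_\infty$, they find $Nu\sim Ra^{1/3}$ and $Re\sim Ra^{2/3}Pr^{-1}$ [2]. The first relation is Malkus' law [3].

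Without modeling, one has upper bounds on $Nu/Ra^{1/3}$. At $Pr=\infty$, Constantin and Doering obtained $(\ln Ra)^{2/3}$ [4], Doering, Otto and Reznikoff $(\ln Ra)^{1/3}$ [5], and Otto and Seis $(\ln\ln Ra)^{1/3}$ [6]. The background method alone stops at $(\ln Ra)^{1/15}$ [7]. At finite $Pr$, Wang extended the first of these bounds to $Pr\gg Ra$ [8], and Choffrut, Nobili and Otto reached $(\ln Ra)^{1/3}$ for $Pr\ge(Ra\ln Ra)^{1/3}$ [9]. More recently, Chanillo and Malchiodi stated the bound $Nu\le C\,Ra^{1/3}$ at $Pr=\infty$ [10]. We give a counterexample to their key estimate below.

In this paper we prove two results for a horizontally periodic layer. First, there are universal constants $C$ and $Ra_0$ such that for $Ra\ge Ra_0$, $Ra^{2/3}\le Pr\le\infty$ and any aspect ratio, every Leray–Hopf solution obeys

$$Nu\le C\,Ra^{1/3}\Lambda^{1/6},\qquad Re\le C\,Ra^{2/3}Pr^{-1}\Lambda^{1/12},\qquad \Lambda=\ln\Big(\ln Ra+\frac{Ra}{Pr}\Big).\tag{1}$$

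Here $Re$ is based on the rms velocity and the layer height. Table I compares (1) with earlier bounds. Second, at $Pr=\infty$ the exponent $1/6$ cannot be lowered using the exact relations on which all these works rest.

| range | earlier bound on $Nu/Ra^{1/3}$ | this paper |
|---|---|---|
| $Ra^{2/3}\le Pr<Ra/\ln Ra$ | $(\ln Ra)^{1/3}$ [9] | $[\ln(Ra/Pr)]^{1/6}$ |
| $Ra/\ln Ra\le Pr<\infty$ | $(\ln Ra)^{1/3}$ [9] | $(\ln\ln Ra)^{1/6}$ |
| $Pr=\infty$ | $(\ln\ln Ra)^{1/3}$ [6] | $(\ln\ln Ra)^{1/6}$ |

TABLE I. Upper bounds, up to constant factors. Ref. [10] is treated in the discussion.

*Approach:* We measure lengths in units of $Ra^{-1/3}$ times the layer height, and times in the corresponding thermal diffusion time. The layer is then $0<z<H=Ra^{1/3}$, with period $\Gamma H$ in $x_1$ and $x_2$. The Boussinesq equations read

$$\partial_tT+u\cdot\nabla T=\Delta T,\qquad Pr^{-1}(\partial_tu+u\cdot\nabla u)-\Delta u+\nabla p=Te_z,\qquad \nabla\cdot u=0.\tag{2}$$

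On the plates $u=0$, with $T=1$ below and $T=0$ above. We take $0\le T\le1$ initially, which the maximum principle preserves.

Let $w=u_z$. An overbar denotes the horizontal mean, $\int F$ stands for $\int_0^H\overline F\,dz$, and $\|F\|^2=\int|F|^2$. By $\langle F\rangle$ we mean the long-time average of $\int F$. It is taken as a generalized limit along times that realize the limit superior defining $Nu$. Constants implied by $\lesssim$ and $\asymp$ are universal.

Put $q=Nu/H=(1+\langle wT\rangle)/H$. Testing the heat equation with functions of $z$ shows that the mean flux is the same at all heights:

$$\langle\varphi\,(wT-\partial_zT)\rangle=q\int_0^H\varphi\,dz\quad\text{for all bounded }\varphi(z).\tag{3}$$

The two balances of the GL theory are

$$\langle|\nabla u|^2\rangle\le qH-1,\qquad\langle|\nabla T|^2\rangle=q.\tag{4}$$

The first is an equality for smooth solutions.

We compare $w$ with the vertical velocity $W=W[T]$ of the Stokes flow driven by $T$. It solves $\Delta^2W=-\Delta_hT$ with clamped conditions, $W=\partial_zW=0$ on both plates. At $Pr=\infty$ one has $w=W$. In horizontal Fourier modes,

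$$\hat W_k(z)=|k|^2\int_0^HG_k(z,y)\,\hat T_k(y)\,dy,$$

where $G_k$ is the symmetric clamped Green function of $(\partial_z^2-|k|^2)^2$. With $\kappa=|k|+1/H$ and $z\ne y$,

$$|\nabla_k^n\partial_z^a\partial_y^{a'}G_k|\lesssim\kappa^{a+a'-3-n}e^{-c\kappa|z-y|}.\tag{5}$$

Indeed, for large $|k|H$, $G_k$ is the free solution $(1+|k||z-y|)e^{-|k||z-y|}/4|k|^3$ plus a combination of $e^{-|k|z}$, $|k|ze^{-|k|z}$ and their mirror images. The linear system for the four coefficients is an exponentially small perturbation of a fixed invertible one. For bounded $|k|H$ one rescales to the unit interval, where $G_k$ is analytic in $k$.

For $a\le2$ the function $\partial_z^aG_k$ is Lipschitz in $y$ and vanishes at $y=0$. Hence

$$|\nabla_k^n\partial_z^aG_k|\lesssim\kappa^{a-3-n}\min(1,\kappa y)\,e^{-c\kappa|z-y|},\qquad a\le2.\tag{6}$$

*Inertial corrections:* Let $\varphi(z)$ be Lipschitz and supported in $[0,d]$, $d\le H$, with $0\le\varphi\le1/z$ and $|\varphi'|\le1/z^2$. Solve $\Delta^2\Phi=\varphi T$ with clamped conditions and set

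$$v=\nabla\partial_z\Phi-e_z\Delta\Phi=(\nabla_h\partial_z\Phi,\,-\Delta_h\Phi).$$

This field is solenoidal and vanishes on the plates. Since $T$ is bounded and $\partial_tT\in L^2_{\rm loc}H^{-1}$, it is an admissible test function in the momentum equation. Integration by parts gives $\int\nabla u:\nabla v=\int\varphi wT$ and $\int Tv_z=\int\varphi WT$. Therefore

$$\langle\varphi(w-W)T\rangle=Pr^{-1}\langle u\cdot\partial_tv+u\otimes u:\nabla v\rangle.\tag{7}$$

For the first term, let $Y$ be the clamped solution of $\Delta^2Y=-\Delta w$. Then $\|\nabla^2Y\|=\|\Delta Y\|\le\|w\|\le H\|\nabla u\|$. Hardy's inequality gives $\|\nabla(\varphi Y)\|\lesssim\|\nabla^2Y\|$. By the heat equation,

$$\int u\cdot\partial_tv=-\int w\,\Delta\partial_t\Phi=\int\varphi Y\,\partial_tT=\int\nabla(\varphi Y)\cdot(uT-\nabla T).$$

The integrand is supported in $z\le d$. Its integral is thus at most $CH\|\nabla u\|\,(d\|\nabla u\|+\|\nabla T\|)$ in modulus.

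For the second term, note that the entries of $\nabla v$ have the form $\nabla_h^{3-a}\partial_z^a\Phi$ with $a\le2$. Split their symbols smoothly into dyadic pieces $\kappa\asymp2^j/H$, $j\ge0$. By (6), each piece is a horizontal convolution whose kernel has $L^1$ norm $\lesssim\min(1,\kappa y)e^{-c\kappa|z-y|}$. Summing the pieces and using $|T|\le1$ yields

$$|\nabla v(x,z)|\lesssim\int_0^d\ln\Big(1+\frac y{|z-y|}\Big)\frac{dy}y\lesssim\frac dz.$$

As in [9], Hardy's inequality now controls the nonlinearity: $\int|u|^2|\nabla v|\lesssim dH\int|u|^2/z^2\lesssim dH\|\nabla u\|^2$. Inserting both estimates and (4) into (7), we get

$$|\langle\varphi(w-W)T\rangle|\lesssim q\,\frac{H^2}{Pr}\,\big(d+H^{-1/2}\big).\tag{8}$$

*Velocity near the plate:* The estimates of this section hold at each instant. The mean square shear of the Stokes flow on the lower plate is

$$S^2=\sum_{k\ne0}|k|^{-2}\,|\partial_z^2\hat W_k(0)|^2.$$

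It is controlled by the flux weighted with $1/z$, whose positivity was discovered in [5]. For a clamped function $f=z^2\zeta$, integration by parts gives

$${\rm Re}\int_0^H\frac{f^*}z(\partial_z^2-|k|^2)^2f\,dz=|\zeta(0)|^2+\int_0^H\Big(z^3|\zeta''|^2+2|k|^2z|(z\zeta)'|^2+|k|^4z^3|\zeta|^2\Big)dz.$$

We take $f=\hat W_k$, keep only the boundary term, divide by $|k|^2$ and sum:

$$S^2\le4\int WT/z.\tag{9}$$

Now fix $z\le1$ and $0<k_0\le1$. Following [6], we separate three ranges of wavenumbers. In each we use $\sum_k|\hat T_k(y)|^2\le1$.

For $|k|>1/z$, (5) gives $|\hat W_k(z)|\lesssim z\int e^{-c|z-y|/z}|\hat T_k(y)|\,dy$. By Minkowski's inequality these modes have $\ell^2$ norm $\lesssim z^2$.

For $|k|<k_0$, Taylor's formula and (5) give

$$\big|\hat W_k(z)-\tfrac12z^2\partial_z^2\hat W_k(0)\big|\lesssim z^3\int_0^H\min(1,y^{-2})\,|\hat T_k(y)|\,dy.$$

These modes have $\ell^2$ norm $\lesssim z^2k_0S+z^3$.

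For $k_0\le|k|\le1/z$, (6) with $a=2$ gives $|G_k(z,y)|\lesssim z^2ye^{-c|k|y}$. By the Cauchy–Schwarz inequality,

$$|\hat W_k(z)|^2\lesssim z^4\int_0^H|k|^2ye^{-c|k|y}\,|\hat T_k(y)|^2\,dy.\tag{10}$$

Throughout this range the weight is $\lesssim\min(1/z,\,1/y,\,1/k_0y^2)$, whose integral is at most $2+\ln(1/k_0z)$. The octaves thus add in mean square, which is what halves the exponent of [6].

Together the three ranges give

$$\big(\overline{W^2}\big)^{1/2}\lesssim z^2\Big[\Big(\ln\frac2{k_0z}\Big)^{1/2}+k_0S\Big],\qquad z\le1.\tag{11}$$

Estimate (10) holds in fact for all $|k|\le1/z$. Using it there, with $y\le H$, we also obtain

$$\overline{W^2}\lesssim z^4\ln(2H/z),\qquad z\le1.\tag{12}$$

*$Nu$ and $Re$ for very large $Pr$:* Let $Pr\ge H^2$ and $B=\ln H+H^3/Pr$. We may assume that $q$ exceeds a large universal constant, since otherwise the bound on $Nu$ already holds.

First take $\varphi=\min(1,1/z)$. Then $\int\varphi\,\partial_zT=-1-\int\varphi'T\le0$, so (3) gives $\langle\varphi wT\rangle\le q(1+\ln H)$. By (8) with $d=H$, it follows that $\langle\varphi WT\rangle\lesssim qB$. By (12), replacing $\varphi$ with $1/z$ costs at most $C(\ln H)^{1/2}$. So (9) shows that the time average of $S^2$ is $\lesssim qB$.

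Next take $\varphi=\delta^{-1}(1-z/\delta)_+$ with $\delta=8/q$. Now $-\int\varphi\,\partial_zT\le1/\delta$. We use (3), then (8) with $d=\delta$, and then (11) with $k_0=(qB)^{-1/2}$:

$$\frac q2\le\frac q8+\langle\varphi wT\rangle\le\frac q8+C\big(1+qH^{-1/2}\big)+\frac C{q^2}\big[\ln(qB)\big]^{1/2}.$$

For large $q$ and $H$, the first two terms on the right are absorbed on the left. Thus $q^6\lesssim\ln q+\ln B$, and so $q\lesssim(\ln B)^{1/6}$. Poincaré's inequality and (4) give $Re\le q^{1/2}H^2/(\pi Pr)$. This proves (1), the first main result.

*Optimality of the bound:* Let $Pr=\infty$. Call a smooth time-independent field $T$ *admissible* with flux $q$ if it has the prescribed plate values, $0\le T\le1$, and

$$\overline{TW[T]}-\partial_z\overline T=q\ \text{ for all }z,\qquad\|\nabla T\|^2=q.\tag{13}$$

Its Stokes flow then satisfies $\|\nabla u\|^2=qH-1$. Let $Nu_*$ be the supremum of $qH$ over admissible fields. This is the variational problem of Howard, Busse and Chan [12], with the maximum principle added.

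The proof above used only these properties, so $Nu_*\lesssim Ra^{1/3}(\ln\ln Ra)^{1/6}$. We now prove the reverse inequality for $\Gamma\ge1$ and large $Ra$.

The plan is to place rolls at $N\asymp\ln\ln H$ heights. Together they induce a vertical velocity of order $\sqrt Nz^2$ near the plate, enough for $q\asymp N^{1/6}$. At their own heights they carry far too much heat. A second field cancels the excess by carrying heat downward, and a third makes the flux exactly constant.

All three depend only on $x=x_1$ and $z$, and have horizontal mean zero. For such a field $\theta$ write $F[\theta]=\overline{\theta W[\theta]}$. The wavenumbers are $k=2\pi m/\Gamma H$ with $m\ge1$, and we sort them into classes $0,1,2$ by $m$ modulo 3. Fluxes and dissipations add when two fields share no wavenumber, or when one is even in $x$ and the other odd.

Fix a smooth bump $0\le b\le1$, $b\not\equiv0$, supported in $[1,4]$. Fix also a smooth nonincreasing cutoff $\xi$ with $\xi(t)=1$ for $t\le1$ and $\xi(t)+\xi(3-t)=1$. We choose a small $\epsilon>0$ first and a large $H$ afterwards. Implied constants depend on neither.

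*Prescribing a positive flux:* We need the two-sided bound

$$G_k(z,y)\asymp z^2\ell\quad\text{for }\ \ell\le H/6,\quad10\le k\ell\le20,\quad0<z\le4\ell,\quad\ell\le y\le4\ell.\tag{14}$$

To prove it, put $f=G_k(\cdot,y)$ and $g=f''-k^2f$. The clamped conditions make $g$ orthogonal to $e^{\pm kz}$, so $g$ changes sign at least twice. Since $g''-k^2g$ is a unit point mass at $y$, $g$ has exactly one simple zero on each side of $y$ and is negative between them. Hence $f''(0)=g(0)>0$. Moreover $f>0$ on the two outer intervals, by integration from the plates, and between them by the maximum principle.

In the limit $H=\infty$ one has, for $z\le y$,

$$4k^3e^{ky}G_k=(1+ky-kz)e^{kz}-(1+ky+kz+2k^2yz)e^{-kz}.$$

The right side is positive at $y=z$ and increases with $y$. Also $G_k/z^2\to ye^{-ky}/2$ as $z\to0$. So (14) follows by scaling and compactness, with $H/\ell\in[6,\infty]$.

Now let $k,\ell$ be as in (14). Let $r\ge0$, $r\not\equiv0$, be smooth and supported in $[\ell,4\ell]$, with $|r''|\le R$. We claim that some $\theta=A(z)\cos kx$, with $A$ supported where $r$ is, satisfies

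$$F[\theta]=r,\qquad|\theta|\lesssim R^{1/2},\qquad\|\nabla\theta\|^2\lesssim R/\ell.\tag{15}$$

Let $\mathcal K$ be the integral operator on $[\ell,4\ell]$ with kernel $k^2G_k\asymp\ell$. The flux is $A\,\mathcal KA/2$. We therefore need $A=2r/f$ with $f=\mathcal K(2r/f)$, a scaling problem of Sinkhorn's type [13].

Normalize $\mathcal K(2r/f)$ to equal 1 at $z=\ell$. This maps the convex set of continuous $f$ with $C^{-1}\le f\le C$ continuously into a compact subset of itself. Schauder's theorem gives $\mathcal K(2r/f)=\lambda f$, and we replace $f$ by $\lambda^{1/2}f$. The resulting $f$ is smooth, with $f^2\asymp\ell\int r$ and $|f'|\lesssim f/\ell$.

Since $|r'|\le3R\ell$, we have $(\max r)^2\le3R\ell\int r$. Also $\int r'^2=-\int rr''\le R\int r$. These two inequalities give the bounds in (15).

*Downward transport:* As in [7] we work with $s=\ln z$. Let $U(s)$ be complex and compactly supported. The velocity $W={\rm Re}\,(kz^2Ue^{ikx})$ is driven by $\theta={\rm Re}\,(e^{ikx}\mathcal LU)/kz^2$, where

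$$\mathcal L=P(\partial_s)-2(kz)^2(\partial_s+2)(\partial_s+1)+(kz)^4,\qquad P(\lambda)=(\lambda+2)(\lambda+1)\lambda(\lambda-1).$$

Its flux is $\frac12{\rm Re}\,(U^*\mathcal LU)$. Wide tilted rolls of growing amplitude carry heat downward, because for real $\sigma$

$${\rm Re}\,P\big((1+i)\sigma\big)=-2\sigma-4\sigma^3-4\sigma^4.\tag{16}$$

By (9), a positive flux elsewhere must compensate. We spread it over so many octaves that it stays bounded.

Let $s_*=\frac14\ln\ln H$ and $\gamma=e^{-2s_*}$. Fix a smooth nonincreasing $\Omega$ with $\Omega(t)=1$ for $t\le0$ and $\Omega(t)=1/t$ for $t\ge2$. For a small $\mu>0$ set

$$\omega(s)=\Omega\big(\mu^2(s-s_*)\big),\qquad\alpha(s)=\int_0^s(\omega^2-\gamma)\,ds',\qquad\tau(s)=\mu\int_0^s\omega\,ds'.$$

Take a smooth real $\eta$ supported in $[-1,1]$ with $\sum_{n\in\mathbb Z}\eta(t-n)^2=1$. Define

$$U_n=\epsilon\,e^{(1+i)\alpha}\eta_n,\qquad\eta_n=\eta(\tau-n),\qquad0\le n\le n_1=\lceil\tau(e^{3s_*})\rceil.$$

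Uniformly in $\mu$, we have $|\partial_s^m\eta_n|\lesssim(\mu\omega)^m$ for $m\ge1$ and $|\partial_s^m\alpha|\lesssim\mu^2\omega^2$ for $m\ge2$. Also $|d\ln\omega/d\tau|\lesssim\mu$, so $\omega$ varies by a bounded factor on each support. A support containing $s$ therefore has length

$$\lesssim1/(\mu\omega)\lesssim\mu^{-1}+\mu(s-s_*)_+.\tag{17}$$

In particular all supports lie in $s\lesssim(\ln H)^{3/4}$, that is, in $z\le H^{o(1)}$. The wavenumber lattice is thus fine enough to give the $U_n$ distinct wavenumbers $k_n$ of class 1 such that the maximum of $k_nz/\mu\omega$ on the support of $U_n$ lies in $[\frac12,1]$. Let $\theta_D$ be the sum of the corresponding temperature fields and $F_D$ its flux.

For $0\le\tau\le n_1$ we have $\sum\eta_n^2=1$, hence $\sum\eta_n\partial_s\eta_n=0$. The terms containing exactly one derivative of $\eta_n$ therefore cancel, and

$$F_D=\tfrac12\epsilon^2e^{2\alpha}\Big[{\rm Re}\,P\big((1+i)\alpha'\big)+O(\mu^2\omega^2)\Big]\le\tfrac12\epsilon^2e^{2\alpha}(3\gamma-\omega^2).\tag{18}$$

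The inequality follows from (16) for small $\mu$. We fix $\mu$ so small that, in addition, the length in (17) is at most $C+\frac12(s-s_*)_+$. Constants may depend on this universal $\mu$ from now on.

On the support of $U_n$ we then have $1/k_nz\lesssim e^{(s-s_*)_+}$. On the other hand $\alpha\le\min(s,s_*)+C$, so $e^\alpha/z\lesssim e^{-(s-s_*)_+}$. At most two supports overlap, and all lie in $z\ge e^{-1/\mu}$. Consequently

$$|\theta_D|+z|\nabla\theta_D|\lesssim\epsilon,\qquad\|\nabla\theta_D\|^2\lesssim1,\qquad|\partial_z^mF_D|\lesssim\epsilon^2z^{2-m}\quad(m\le2).\tag{19}$$

For $0\le s\le s_*$ we have $\omega=1$ and $e^\alpha\asymp z$. Everywhere $\gamma e^{2\alpha}\lesssim1$. Where $\tau\ge n_1$, we have $\alpha\le s_*+C-e^{s_*}<0$, so $|F_D|\lesssim1$ there. With (18), this gives

$$F_D\le-c\,\epsilon^2z^2\quad\text{for }1\le z\le e^{s_*},\qquad F_D\le C\quad\text{for all }z.\tag{20}$$

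*Thermal boundary layer:* Let $N=\lfloor s_*/4\rfloor$ and $\ell_j=8^jN$ for $1\le j\le N$, so that $4\ell_N\le e^{s_*}$. Choose wavenumbers $p_j$ of class 0 with $10\le p_j\ell_j\le20$. Define the rolls and a planform by

$$\theta_R=\epsilon^2\sum_{j=1}^Nb(z/\ell_j)\cos p_jx,\qquad h(x)={\rm Im}\prod_{j=1}^N\Big(1+\frac i{\sqrt N}\cos p_jx\Big).$$

The product is the classical one from the theory of lacunary series [14]. It obeys $|h|\le(1+1/N)^{N/2}<2$, and its wavenumbers are of class 0 and $\lesssim1/N$. Since $p_j\ge4p_{j+1}$, the sums of the $p_j$ with coefficients $0,\pm1$ are all distinct. Hence $\overline h=0$ and $\overline{h\cos p_jx}=1/(2\sqrt N)$. By (14) and (5),

$$M(z):=\overline{h\,W[\theta_R]}\asymp\epsilon^2\sqrt N\,z^2,\qquad|M'|\lesssim M/z,\qquad0<z\le4\ell_1.\tag{21}$$

Now set $q=\epsilon N^{1/6}$. For $\frac14\le q\delta\le\frac12$ define

$$\theta_B=\beta(z)h(x),\qquad\beta=\frac qM\,\big[1-\xi(z/\delta)\big]\,\xi(z/N).$$

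The function $\beta$ is supported in $[\delta,2N]$, and $\beta+z|\beta'|\lesssim\epsilon\delta^2/z^2$. So $|\theta_B|\lesssim\epsilon$ and $\|\nabla\theta_B\|^2\lesssim\epsilon^2q$.

The flow that $\theta_B$ itself drives is weak. By (5), $k^2|G_k(z,y)|\lesssim ky^2$, so the rms value of $W[\theta_B]$ is $\lesssim\epsilon\delta^2$ at every height. For $z>2N$, each $z$-derivative of its mode $p_j$ gains a factor $p_j$. It follows that

$$F[\theta_R+\theta_B]=q\big[1-\xi(z/\delta)\big]\xi(z/N)+E_B+F_R.\tag{22}$$

Here $E_B=F[\theta_B]$ obeys $|E_B|\lesssim\epsilon\delta^2\beta$. The term $F_R=\overline{\theta_RW[\theta_R+\theta_B]}$ is supported in $[8N,e^{s_*}]$ and obeys $|\partial_z^mF_R|\lesssim\epsilon^4z^{2-m}$ for $m\le2$.

*Matching the flux and the dissipation:* Put $E=E_B+\xi(z)F_D$. It vanishes outside $[\delta,2N]$, depends continuously on $\delta$, and satisfies $\sup|E|+\int|E|\lesssim\epsilon^2$. Since $\int_0^\infty\xi\,dt=\frac32$, the intermediate value theorem gives a $\delta$ with

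$$\int_0^{H/2}\big[q\,\xi(z/\delta)-E\big]dz=\tfrac12,\qquad q\delta=\tfrac13+O(\epsilon^2).\tag{23}$$

The flux that is still missing is

$$r=q\big[1-\xi(z/N)\big]-\big[1-\xi(z)\big]F_D-F_R.$$

It vanishes for $z\le1$ and is nonnegative. Indeed, for $1\le z\le e^{s_*}$ the downward flux (20) dominates $F_R$ when $\epsilon$ is small. For larger $z$ we have $r\ge q-C>0$. Moreover $|\partial_z^mr|\lesssim\epsilon^2z^{2-m}$ for $m\le2$, by (19) and $q\le\epsilon^2N^2$.

For $\ell=H/6,\,H/12,\dots$ apply (15) to each nonzero piece $[\xi(z/2\ell)-\xi(z/\ell)]\,r$. Use a wavenumber of class 2 with $10\le k\ell<20$. These finitely many pieces add up to $\xi(3z/H)\,r$, and at most two overlap. The sum $\theta_C$ of the resulting fields has this flux, with $|\theta_C|\lesssim\epsilon$ and $\|\nabla\theta_C\|^2\lesssim1$.

By (22), the field $\theta=\theta_R+\theta_B+\theta_D+\theta_C$ has

$$F[\theta]=q\big[1-\xi(z/\delta)\big]\,\xi(3z/H)+E.$$

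Define the mean temperature by $\overline T(0)=1$ and $\partial_z\overline T=E-q\,\xi(z/\delta)$ for $z\le H/2$. By (23) it equals $\frac12$ for $2N\le z\le H/2$. Extend it by $\overline T(H-z)=1-\overline T(z)$, and put

$$T=\overline T(z)+\theta(x_1,z)-\theta(x_2,H-z).$$

The two fluctuating parts have no wavevector in common, so their fluxes add. The symmetry of $\xi$ then gives the first condition in (13) exactly.

For $z\le\delta$ we have $T=1-qz$, and similarly at the upper plate. In between, $\overline T$ is within $O(\epsilon^2)$ of $[\frac13,\frac23]$ and $|\theta|\lesssim\epsilon$. Hence $0\le T\le1$.

The thermal dissipation is

$$\|\nabla T\|^2=q\Big[\tfrac23\int_0^\infty\xi^2\,dt+O(\epsilon^2)\Big]+O(1)<q,$$

because $\int_0^\infty\xi^2dt<\frac32$. To reach equality, consider $\theta_K=K^{-1/2}b(12z/H)\sin Kx$ with $K$ of class 2. It is supported where $r=q$ and $\xi(3z/H)=1$. As $K\to\infty$ its dissipation diverges, while by (5) its flux tends to zero in $C^2$.

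For large $K$, therefore, $r-F[\theta_K]$ has all the properties of $r$ used above. Repeat the construction of $\theta_C$ for it, with sines in place of cosines, and add $\theta_K$. The result $\tilde\theta_C$ is odd in $x$ and has the same flux as the even field $\theta_C$.

Now replace $\theta_C$ by $\theta_C\cos t+\tilde\theta_C\sin t$. This changes neither the flux nor the bound $|\theta|\lesssim\epsilon$. As $t$ goes from $0$ to $\pi/2$, $\|\nabla T\|^2$ passes through $q$. At that value of $t$ the field $T$ is admissible with flux $q=\epsilon N^{1/6}$.

We have arrived at the second main result. For $\Gamma\ge1$ and large $Ra$,

$$c\,Ra^{1/3}(\ln\ln Ra)^{1/6}\le Nu_*\le C\,Ra^{1/3}(\ln\ln Ra)^{1/6}.\tag{24}$$

*Discussion of the remaining logarithm:* The argument of Chanillo and Malchiodi [10] asserts that, at $\Gamma=1$, every $\theta$ with $|\theta|\le1$ satisfies $|\overline{\theta W[\theta]}|\le C$ for $z\le1$, uniformly in $H$. The estimate is also quoted and used in this form in [11].

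The fields just constructed violate it, and a simpler example suffices. Take $\ell_j=8^j\le H/6$, so that now $N\asymp\ln H$, with $p_j$ and $h$ as before. Set

$$\theta=\sum_{j=1}^Nb(z/\ell_j)\cos p_jx+\tfrac12h(x)\,\mathbf 1_{z\le1}.$$

Then $|\theta|\le1$. The self-induced flux of the last term is bounded, because $k^2|G_k(z,y)|\lesssim1$ for $z,y\le1$. The computation (21) thus gives

$$\overline{\theta W[\theta]}\ge c\,z^2(\ln H)^{1/2}-C,\qquad z\le1.$$

The same example contradicts Proposition 3.2 in the arXiv version of [10]. That proposition is derived from a variant of a Coifman–Meyer inequality in which one factor may change from scale to scale, as the rolls do here.

This does not disprove $Nu\le C\,Ra^{1/3}$ for actual flows, since our fields are not claimed to solve the heat equation. That bound is neither proved nor refuted here. Result (24) shows that a proof of it must use more of the heat equation than the maximum principle and (13).

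*Relation to experiment:* Our constants are not optimized, sidewalls are not included, and a double logarithm cannot be resolved in measurements. The proof does, however, identify a measurable quantity that controls any excess over the one-third law, namely the temperature variance away from the plate:

$$I=\big\langle\mathbf 1_{z>1}\,(T-\overline T)^2/z\big\rangle.$$

Keep the variance when summing (10) over $0<|k|\le1/z$. The time average of $\overline{W^2}$ is then $\lesssim z^4[\ln(2/z)+I]$. The last step in the proof of (1) now gives, for all $Pr\ge Ra^{2/3}$,

$$Nu\le C\,Ra^{1/3}(1+I)^{1/6}.$$

If the variance decays like any fixed power of the distance $\min(z,H-z)$ from the plates, uniformly in $Ra$ and $Pr$, then $I$ is bounded. In that case the GL laws of regime $III_\infty$ hold as upper bounds with no correction at all.
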